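\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Setup}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\GG{\mathcal{G}}
\def\DD{\mathcal{D}}
\def\UU{\mathcal{U}}
\def\SL{\mathrm{SL}}

\begin{document}

\title{On simplicity of Hecke eigenvalues in level one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F11 (primary); 11F25, 11F33 (secondary)}
\keywords{Hecke polynomials; Maeda's conjecture; supersingular elliptic curves; congruences between eigenforms}

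\begin{abstract}
Maeda's conjecture predicts that the Hecke operator $T_p$ has no repeated eigenvalue on modular forms of level one and any given weight. We prove this prediction, in all weights simultaneously, for an explicit set of primes $p$ of density $199/245$. The proof realizes $T_p$ as a small perturbation of a differential operator of order at most $2$ on a $5$-adic or $7$-adic supersingular disc. As an application, we show that a single Hecke eigenvalue controls the congruences modulo powers of $5$, or of $7$, between eigenforms of equal weight. We also show that a level one eigenform of unknown weight is determined by its coefficients $a_2$ and $a_3$.
\end{abstract}

\maketitle

\section{Introduction}

The space $M_k$ of modular forms of weight $k$ for $\SL_2(\ZZ)$ has a basis of Hecke eigenforms, and the whole family of Hecke operators separates the members of this basis. One expects that each $T_p$ already does so by itself. In other words, the characteristic polynomial of $T_p$ on $M_k$ should be squarefree for every prime $p$ and every $k$.

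For given $p$ and $k$, this is a finite computation. The difficulty is to fix $p$ and treat all weights. As $k$ grows, about $k/12$ normalized cuspidal eigenvalues crowd into the interval $[-2,2]$, and one has to exclude even a single coincidence among them.

\subsection{History}
Maeda's conjecture (\cite{HM}) asserts that, for $n>1$, the characteristic polynomial of $T_n$ on the space $S_k$ of cusp forms is irreducible, with the full symmetric group as Galois group. Ghitza and McAndrew (\cite{GM}) checked it for $T_2$ and $k \leq 12000$. Several results transfer the conjecture from one operator to another in a weight where it is already known. Conrey, Farmer and Wallace (\cite{CFW}) do this for a set of primes of density $5/6$ by factoring Hecke polynomials modulo $5$ and $7$; see also Baba--Murty (\cite{BM}) and Ahlgren (\cite{A}). Separability of Hecke polynomials is also expected on newforms of squarefree level (see \cite[Section 5]{CG}).

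Much less is known without assuming a case of Maeda's conjecture. The trace formula bounds the multiplicity of an eigenvalue of $T_p$ by $O_p(k/\log k)$ (Murty--Sinha \cite{MS}). Calegari and Talebizadeh Sardari (\cite{CT}) compare global and local deformation rings at $p$ to prove that the eigenvalue $0$ occurs for only finitely many level one eigenforms. For an individual small prime, such a comparison can also be brought to bear on the other eigenvalues; to our recollection, this idea is due to Chenevier for $p=2$. We claim no priority for individual small primes. Our concern is with infinite sets of primes, and we know of no earlier proof that infinitely many $T_p$ have simple eigenvalues in all weights.

A related problem is to distinguish eigenforms whose weights may differ. Ghitza (\cite{G}) showed that level one eigenforms of different weights differ in one of $a_2$, $a_3$, $a_4$. Vilardi and Xue (\cite{VX}) showed that $a_2$ determines the eigenform if Maeda's conjecture holds. We refer to \cite{CJ} and \cite[Section 7]{CDN} for further work on this question.

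\subsection{Aim and Setup}
We aim to prove simplicity of the eigenvalues of $T_p$, with no exceptional weights, for most primes $p$. Throughout, $k \geq 4$ is even. An \emph{eigenform} is a Hecke eigenform $f=\sum a_n(f)q^n$ in some $M_k$, cuspidal or Eisenstein, with $a_1(f)=1$.

Let $\PP$ be the set of primes $p$ satisfying at least one of the following conditions:
\begin{enumerate}
\item[(a)] $p$ has order $10$ or $20$ in $(\ZZ/25\ZZ)^\times$;
\item[(b)] $p$ has order $42$ in $(\ZZ/49\ZZ)^\times$;
\item[(c)] $p$ has order $21$ in $(\ZZ/49\ZZ)^\times$, and $4p=r^2+7s^2$ for integers $r,s$ with $7 \nmid s$.
\end{enumerate}

\subsection{Main results}

\begin{thmA}[see Theorem~\ref{fivethm}, Theorem~\ref{seventhm}]\label{thma}
If $p \in \PP$, then the characteristic polynomial of $T_p$ on $M_k$ is squarefree for every $k$.
\end{thmA}

It follows that, for $p \in \PP$, the number $a_p(f)$ generates the coefficient field of every eigenform $f$ (Corollary~\ref{fieldcor}). Theorem~\ref{fivethm} also gives a criterion for $T_n$ with $n$ composite.

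The proof of Theorem~\ref{thma} rests on an inequality, and so it also says something about congruences.

\begin{thmA}[see \S\ref{congsec}]\label{thmb}
Let $\ell \in \{5,7\}$ and let $p$ be a prime which is a primitive root modulo $\ell^2$. Let $f$ and $f'$ be eigenforms of the same weight, and let $\mathfrak{l}$ be a prime above $\ell$ in a number field containing their coefficients. If $a_p(f) \equiv a_p(f') \pmod{\mathfrak{l}^m}$, then $a_n(f) \equiv a_n(f') \pmod{\mathfrak{l}^m}$ for all $n \geq 1$ prime to $\ell$.
\end{thmA}

For instance, one can take $(\ell,p)=(5,2)$ or $(7,3)$. By comparison, Sturm's bound modulo prime powers (\cite{CKR}) involves about $k/12$ coefficients. Our last result allows the weights to differ.

\begin{thmA}[see Theorem~\ref{twothm}]\label{thmc}
If $f$ and $f'$ are eigenforms of arbitrary weights with $a_2(f)=a_2(f')$ and $a_3(f)=a_3(f')$, then $f=f'$.
\end{thmA}

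\subsection{The set $\PP$}
Condition (a) says that
$$p \equiv 2,3,4,8,9,12,13,14,17,19,22 \text{ or } 23 \pmod{25},$$
and it holds for $3/5$ of all primes. The congruence conditions (a) and (b) together cover $5/7$ of all primes. The set $\PP$ has density $199/245 > 0.81$ (Lemma~\ref{denslem}). It contains every prime below $31$ other than $7$.

\subsection{Sketch of proofs of main results}
We work at an auxiliary prime $\ell \in \{5,7\}$ different from $p$. There is only one supersingular elliptic curve $E_0$ in characteristic $\ell$. We evaluate modular forms on a disc of lifts of $E_0$, using the position $w$ of the Hodge line as coordinate. In this coordinate, $T_p$ is a sum of linear substitutions indexed by the endomorphisms of $E_0$ of degree $p$.

After restriction to smaller discs, Taylor's formula turns $T_p$ into a $2 \times 2$ or $4 \times 4$ matrix of differential operators of infinite order. Modulo $\ell$, this matrix is constant and diagonal. At the next order, its diagonal entries are polynomials of degree at most $2$ in $\theta=w\frac{d}{dw}$. We read off their coefficients from Eisenstein series of weight at most $8$ and, for condition (c), from the elliptic curve $X_0(49)$. For $p \in \PP$, we find that an eigenfunction of $T_p$ is determined by two initial values if $p$ is not a square modulo $\ell$, and by four if it is.

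On the other hand, each modular eigenform provides two independent eigenfunctions, the second one being its transform under the Frobenius endomorphism of $E_0$. When $p$ is a square modulo $\ell$, a quadratic twist provides two more. So there is no room for a second eigenform with the same eigenvalue.

The constant term of our expansion is Serre's quaternionic description of modular forms modulo $\ell$ (\cite{S}); see Howe (\cite{H}) for an $\ell$-adic version. The coordinate $w$ is a rescaled Gross--Hopkins period (\cite{GH}), which Goren and Kassaei (\cite{GK}) use to study Hecke orbits on supersingular discs. Expanding group elements in a completed enveloping algebra is a technique of Ardakov and Wadsley (\cite{AW}), and Fu (\cite{F}) used it to bound multiplicities uniformly in the weight. We do not need the results of these papers, but we are indebted to their ideas.

\subsection{Remarks on general case}
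We do not prove simplicity for every $p$. A set of primes of density $46/245$, beginning with $7$, is left over. For these primes, at each available $\ell$, either the polynomials in $\theta$ degenerate or too many constant terms coincide. Our estimates do not apply at $\ell=2,3$, where $\ell$ divides the order of $\mathrm{Aut}(E_0)$ and the denominators in Taylor's formula are too large. We also do not prove that any Hecke polynomial is irreducible.

\subsection{Structure of the paper}
Notation and standard facts on elliptic curves are in \S\ref{prelimsec}. In \S\ref{discsec}, we embed several copies of $M_k$ in a space $V_k$ of $\ell$-adic analytic functions. The expansion of Hecke operators on $V_k$ and the key estimate occupy \S\ref{diffsec}. We deduce Theorem~\ref{thma} in \S\ref{mainsec}, and Theorems~\ref{thmb} and~\ref{thmc} in \S\ref{appsec}.

\section{Preliminaries}\label{prelimsec}

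\subsection{Notations and setup}

\begin{setup}\label{basic}
Let $\ell \in \{5,7\}$. Let $E_0$ be the unique supersingular elliptic curve over $\overline{\FF}_\ell$, and let $\OO=\mathrm{End}(E_0)$. The group $\OO^\times$ is cyclic; we denote its order by $e$. Thus $j(E_0)=0$ and $e=6$ if $\ell=5$, while $j(E_0)=1728$ and $e=4$ if $\ell=7$. The letter $n$ denotes a positive integer prime to $\ell$.
\end{setup}

Let $C$ be the completion of $\overline{\QQ}_\ell$, with absolute value $|\cdot|$ and ring of integers $\OO_C$. Fix $\varpi \in C$ with $\varpi^2=\ell$. Inside $\OO_C$, put $W=W(\FF_{\ell^2})$, with Frobenius $a \mapsto a^\sigma$, and $R_0=W(\overline{\FF}_\ell)[\varpi]$. Angle brackets, as in $C\langle w\rangle$, denote rings of series whose coefficients tend to $0$. From now on, $M_k$ is the space of forms with coefficients in $C$. The operators $T_n$ on it are diagonalizable.

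We write $\sigma_i(n)=\sum_{d \mid n}d^i$, and $\chi$ for the Legendre symbol modulo $\ell$. Let $[n]$ be the Teichm\"uller representative of $n$, and define $q_n \in \ZZ_\ell$ by $n=[n](1+\ell q_n)$. Then
\begin{equation}\label{fermat}
n^\ell \equiv [n] \pmod{\ell^2}, \qquad \ell q_n \equiv 1-n^{\ell-1} \pmod{\ell^2}.
\end{equation}

For $a,b \in W$, put
$$g(a,b)=\begin{pmatrix} a & \varpi b^\sigma \\ \varpi b & a^\sigma \end{pmatrix}.$$
The matrices $g(a,b)$ with $a \in W^\times$ form a group $\GG$, which acts on column vectors $v=(x,y) \in C^2$. Let $\Delta=\mu_{\ell^2-1} \subset W^\times$. We identify $t \in \Delta$ with $g(t,0)=\mathrm{diag}(t,t^\ell)$. Then $\GG$ is the semidirect product of $\Delta$ and a normal pro-$\ell$ subgroup. We will use the characters
$$\nu(t)=t^{\ell+1}, \qquad \alpha(t)=t^{\ell-1}$$
of $\Delta$. On the subgroup $\mu_e$, the character $\nu$ is trivial and $\alpha$ has order $e/2>1$.

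\subsection{Background results}
Following Katz (\cite[Chapter 1]{K}), we regard $f \in M_k$ as a function of an elliptic curve $E$ and a non-zero invariant differential $\omega$, with $f(E,c\omega)=c^{-k}f(E,\omega)$. In these terms,
\begin{equation}\label{heckedef}
(T_nf)(E,\omega)=n^{k-1}\sum_{\psi : E' \to E} f(E',\psi^*\omega),
\end{equation}
where $\psi$ runs over the $\sigma_1(n)$ isomorphism classes of isogenies of degree $n$ with target $E$.

Let $D=H^1_{\mathrm{cris}}(E_0/W(\overline{\FF}_\ell))$. As $E_0$ is supersingular, $D$ has a basis $\omega_1,\omega_2$ on which the semilinear Frobenius acts by $F\omega_2=\omega_1$ and $F\omega_1=\ell\omega_2$. The Hodge line in $D/\ell D$ is the kernel of $F$, so it is spanned by $\omega_1$. The endomorphisms of $D$ commuting with $F$ are the maps
$$\omega_1 \mapsto a\omega_1+\ell b\omega_2, \qquad \omega_2 \mapsto b^\sigma\omega_1+a^\sigma\omega_2 \qquad (a,b \in W).$$
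In the basis $(\omega_1,\varpi\omega_2)$ of $D \otimes C$, such a map has matrix $g(a,b)$. For $\gamma \in \OO$, let $g_\gamma$ be the matrix of $\gamma^*$ in this basis. The map $\gamma \mapsto g_\gamma$ is injective and reverses products, and $\det g_\gamma=\deg\gamma$. Put
$$\Sigma_n=\{g_\gamma \mid \gamma \in \OO,\ \deg\gamma=n\} \subset \GG.$$
The group $\Sigma_1$ has order $e$, which is prime to $\ell$. By the Schur--Zassenhaus theorem, it is conjugate in $\GG$ to $\mu_e$. Changing the basis by an automorphism of $(D,F)$, we may and do assume that $\Sigma_1=\mu_e$.

\begin{lem}\label{quatlem}
\begin{enumerate}
\item The set $\Sigma_n$ has $e\sigma_1(n)$ elements. It is stable under multiplication by $\mu_e$ on either side and under $g(a,b) \mapsto g(a^\sigma,-b)$.
\item There is a matrix $J \in \mathrm{GL}_2(\OO_C)$, with diagonal entries divisible by $\varpi$, such that $J\Sigma_nJ^{-1}=\Sigma_n$ for all $n$.
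\end{enumerate}
\end{lem}
\begin{proof}
Every curve isogenous to $E_0$ is isomorphic to $E_0$. So each isomorphism class of isogenies of degree $n$ with target $E_0$ is represented by exactly $e$ elements of $\OO$. The map $g(a,b) \mapsto g(a^\sigma,-b)$ takes a matrix to its adjugate, and hence corresponds to passing to the dual isogeny. This gives the first part.

Let $\pi \in \OO$ be a Frobenius endomorphism of degree $\ell$. Both $\pi\OO$ and $\OO\pi$ are the ideal of inseparable endomorphisms, so $\pi$ normalizes $\OO$. Write $g_\pi=g(a,b)$. The equation $aa^\sigma-\ell bb^\sigma=\ell$ forces $\ell \mid a$. Therefore $J=\varpi^{-1}g_\pi$ has the required properties.
\end{proof}

Let $R$ be $R_0$ or $R_0\langle w\rangle$. A \emph{lift} of $E_0$ to $R$ is an elliptic curve $E/R$ together with an isomorphism between its reduction modulo $\varpi$ and $E_0 \otimes R/\varpi R$. Since $\ell-1>2$, the ideal $\varpi R$ has topologically nilpotent divided powers. So the deformation theory of Serre--Tate and Grothendieck--Messing (\cite[Chapter V]{M}) takes the following form.

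\begin{thm}\label{gmthm}
For every lift $E$ to $R$, there is a canonical isomorphism $H^1_{\mathrm{dR}}(E/R) \simeq D \otimes R$, compatible with base change. Taking the Hodge line gives a bijection from the isomorphism classes of lifts to the rank one direct summands of $D \otimes R$ congruent to $R\omega_1$ modulo $\varpi$. An element $\gamma \in \OO$ extends to a homomorphism of lifts $E' \to E$ if and only if $\gamma^*$ carries the Hodge line of $E$ into that of $E'$. In that case, the extension induces $\gamma^*$ on de Rham cohomology.
\end{thm}

\section{Modular forms on a supersingular disc}\label{discsec}

\subsection{Linearization of Hecke operators}
Let $\UU=\{(x,y) \in C^2 \mid |x|=1,\ |y| \leq 1\}$. This set is stable under $\GG$. Let $\mathcal{E}$ be the lift of $E_0$ to $R_0\langle w\rangle$ whose Hodge line is spanned by $\omega_1+w\varpi\omega_2$. For $f \in M_k$ and $(x,y) \in \UU$, put
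$$\varphi_f(w)=f(\mathcal{E},\omega_1+w\varpi\omega_2) \in C\langle w\rangle, \qquad \Phi_f(x,y)=x^{-k}\varphi_f(y/x).$$
If $f$ is defined over $\ZZ_\ell$, then $\varphi_f$ lies in $R_0\langle w\rangle$ and is congruent modulo $\varpi$ to the constant $f(E_0,\omega_1)$.

For a function $\Phi$ of degree $-k$ on a $\GG$-stable subset of $C^2$, we define
\begin{equation}\label{heckelin}
(T_n\Phi)(v)=\frac{n^{k-1}}{e}\sum_{g \in \Sigma_n}\Phi(gv).
\end{equation}
Here, degree $-k$ means that $\Phi(cv)=c^{-k}\Phi(v)$ for $c \in \OO_C^\times$.

\begin{prop}\label{linprop}
The linear map $f \mapsto \Phi_f$ is injective, and $T_n\Phi_f=\Phi_{T_nf}$. In particular, $\Phi_f$ is invariant under $\mu_e$.
\end{prop}
\begin{proof}
For $v=(x,y) \in R_0^\times \times R_0$, put $\omega_v=x\omega_1+y\varpi\omega_2$, and let $E_v$ be the lift to $R_0$ with Hodge line $R_0\omega_v$. Then $\Phi_f(v)=f(E_v,\omega_v)$.

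Let $\gamma \in \OO$ have degree $n$. Since $\gamma^*\omega_v=\omega_{g_\gamma v}$, Theorem~\ref{gmthm} extends $\gamma$ to an isogeny $E_{g_\gamma v} \to E_v$ which pulls $\omega_v$ back to $\omega_{g_\gamma v}$. The group scheme $E_v[n]$ is constant over $R_0$. So reduction is a bijection between the classes of isogenies of degree $n$ with target $E_v$ and those with target $E_0$. As $\gamma$ varies, we therefore obtain each class exactly $e$ times, and \eqref{heckedef} gives $\Phi_{T_nf}(v)=(T_n\Phi_f)(v)$. For $v=(1,w)$, both sides are elements of $C\langle w\rangle$. They agree at infinitely many points, so they are equal. The case $n=1$ gives the invariance under $\mu_e$.

As $R_0$ is a strictly henselian discrete valuation ring, elliptic curves over $R_0$ with the same $j$-invariant are isomorphic. Hence at most $e$ isomorphism classes of lifts have a given $j$-invariant, and the curves $E_{(1,w)}$, for $w \in R_0$, have infinitely many $j$-invariants. A non-zero modular form vanishes at only finitely many $j$-invariants. This proves injectivity.
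\end{proof}

\subsection{The space $V_k$}
Let
$$\Omega=\{(x,y) \in C^2 \mid |x|=|y|=1,\ |(y/x)^{\ell+1}-1|<1\}.$$
It lies above the $\ell+1$ disjoint discs $|w-\zeta|<1$, where $w=y/x$ and $\zeta \in \mu_{\ell+1}$. The matrix $g(a,b) \in \GG$ multiplies the residue class of $w$ by that of $a^{\ell-1}$. So $\GG$ preserves $\Omega$ and permutes these discs by analytic isomorphisms. The subgroup $\Delta$ permutes them transitively, and the stabilizer of each is the group of scalars $\mu_{\ell-1}$.

\begin{defi}
Let $V_k$ be the space of $\mu_e$-invariant functions $\Phi : \Omega \to C$ of degree $-k$ such that, on each disc $|w-\zeta|<1$, the function $\Phi(1,w)$ is a power series in $w-\zeta$ with bounded coefficients.
\end{defi}

The operators \eqref{heckelin} preserve $V_k$.

\begin{prop}\label{doubleprop}
There is an injective map $M_k \oplus M_k \to V_k$ commuting with all $T_n$. Moreover, if $\lambda$ is an eigenvalue of $T_n$ on $M_k$ with multiplicity $m$, then
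$$\dim\ker(T_n-\lambda \mid V_k) \geq \begin{cases} 2m & \text{if } \chi(n)=-1,\\ 4m & \text{if } \chi(n)=1.\end{cases}$$
\end{prop}
\begin{proof}
The matrix $J$ of Lemma~\ref{quatlem} maps the set $\{|x| \leq 1,\ |y|=1\}$ to $\UU$. On this set, define $\Phi_f^*(v)=\Phi_f(Jv)$. As $J$ normalizes every $\Sigma_n$, the function $\Phi_f^*$ is $\mu_e$-invariant and $T_n\Phi_f^*=\Phi^*_{T_nf}$. We have $\Phi_f^*(x,1) \in C\langle x\rangle$. So, on the circle $|w|=1$,
$$\Phi_f(1,w) \in C\langle w\rangle, \qquad \Phi_f^*(1,w) \in w^{-k}C\langle w^{-1}\rangle.$$
Since $k>0$, these two subspaces of $C\langle w,w^{-1}\rangle$ meet only in $0$. A non-zero element of $C\langle w,w^{-1}\rangle$ has finitely many zeros, so it cannot vanish on any of our discs. Hence $(f,f') \mapsto (\Phi_f+\Phi_{f'}^*)|_\Omega$ is injective. Denote its image by $I \subset V_k$.

Define $\varepsilon : \Omega \to \{\pm 1\}$ by $\varepsilon=\zeta^{(\ell+1)/2}$ above the disc $|w-\zeta|<1$. For $g=g(a,b) \in \Sigma_n$, we have $a^{\ell+1} \equiv n \pmod{\ell}$, and so $\varepsilon(gv)=\chi(n)\varepsilon(v)$. Thus multiplication by $\varepsilon$ preserves $V_k$, and it commutes with $T_n$ if $\chi(n)=1$.

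It remains to see that $I \cap \varepsilon I=0$. Suppose $\Phi=\varepsilon\Psi$ with $\Phi,\Psi \in I$. Looking at a disc where $\varepsilon=1$, we get $\Phi=\Psi$ as Laurent series. Looking at a disc where $\varepsilon=-1$, we get $\Phi=-\Psi$. So $\Phi=0$.
\end{proof}

We now describe $V_k$ in terms of a single disc. Let $H$ be the space of power series in $w-1$ over $C$ with bounded coefficients. Let $\Xi_k$ be the set of characters $\xi : \Delta \to W^\times$ which are trivial on $\mu_e$ and satisfy $\xi(t)=t^{-k}$ on $\mu_{\ell-1}$. For $\Phi \in V_k$ and $\xi \in \Xi_k$, define $\Phi_\xi \in H$ by
$$\Phi_\xi(w)=\frac{1}{\ell^2-1}\sum_{s \in \Delta}\xi(s)^{-1}\Phi(s \cdot (1,w)), \qquad |w-1|<1.$$
Decomposing $V_k$ under $\Delta$, we see that $\Phi \mapsto (\Phi_\xi)_\xi$ is an isomorphism
\begin{equation}\label{decomp}
V_k \simeq \bigoplus_{\xi \in \Xi_k}H.
\end{equation}
The right side depends only on $k$ modulo $\ell-1$. Choosing an integer $j$ with $2j \equiv -k \pmod{\ell-1}$, we have
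\begin{equation}\label{chars}
\Xi_k=\begin{cases} \{\nu^j,\ \nu^{j+2}\} & \text{if } \ell=5,\\ \{\nu^j,\ \nu^j\kappa,\ \nu^j\kappa^2,\ \nu^j\kappa^3\} & \text{if } \ell=7.\end{cases}
\end{equation}
Here, for $\ell=7$, the character $\kappa=\alpha^2$ is $t \mapsto t^{12}$. It has order $4$, and $\kappa^2=\nu^3$.

\section{Hecke operators as differential operators}\label{diffsec}

\subsection{A norm}
Let $\theta=w\frac{d}{dw}$. For $\varphi \in H$ and $\Phi \in V_k$, put
$$\|\varphi\|=\sup_{i \geq 0}|(\theta^i\varphi)(1)|, \qquad \|\Phi\|=\max_{\xi \in \Xi_k}\|\Phi_\xi\|.$$
The number $\|\varphi\|$ is at most the Gauss norm of $\varphi$, that is, the supremum of the absolute values of its coefficients. It vanishes only for $\varphi=0$. So these are ultrametric norms. The operator $\theta$ has norm at most $1$. So has multiplication by $w^{\pm 1}$, because $\theta^i(w^{\pm 1}\varphi)=w^{\pm 1}(\theta \pm 1)^i\varphi$.

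Let $\DD$ be the $\OO_C$-module of families of operators on $H$, indexed by $k$, of the form
$$N(k)=\sum_{i \geq 0}c_i\,k^{m_i}w^{r_i}\theta^{s_i}, \qquad c_i \in \OO_C,\quad c_i \to 0,\quad r_i \in \ZZ,\quad m_i,s_i \in \ZZ_{\geq 0}.$$
Applied to an element of $H$, such a series converges in the Gauss norm, and hence in $\|\cdot\|$. Therefore,
\begin{equation}\label{lip}
\|N(k)\varphi\| \leq \|\varphi\|, \qquad \|(N(k)-N(k'))\varphi\| \leq |k-k'|\,\|\varphi\|.
\end{equation}

\begin{lem}\label{odelem}
Let $P \in \OO_C[X]$ be congruent modulo $\varpi$ to a polynomial $P_0$ of degree $d \geq 1$ with unit leading coefficient. Then every $\varphi \in H$ satisfies
$$\|\varphi\| \leq \max\Big(\|P(\theta)\varphi\|,\ \max_{0 \leq i<d}|(\theta^i\varphi)(1)|\Big).$$
\end{lem}
\begin{proof}
The number $(\theta^{i+d}\varphi)(1)$ is an $\OO_C$-linear combination of $(\theta^iP_0(\theta)\varphi)(1)$ and the numbers $(\theta^{i'}\varphi)(1)$ with $i'<i+d$. By induction on $i$, the inequality holds for $P_0$. It follows for $P$, since $\|P_0(\theta)\varphi\| \leq \max(\|P(\theta)\varphi\|,|\varpi|\,\|\varphi\|)$.
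\end{proof}

\subsection{Expansion of $T_n$}
Every $g \in \Sigma_n$ can be written uniquely as
$$g=t_g \cdot g(1+\ell c_g,d_g), \qquad t_g \in \Delta,\quad c_g,d_g \in W.$$

\begin{defi}\label{coefdef}
For a character $\xi$ of $\Delta$, define elements of $W$ by
\begin{align*}
\Lambda_\xi&=\frac1e\sum_{g \in \Sigma_n}\xi(t_g), & A_\xi&=\frac1e\sum_{g \in \Sigma_n}\xi(t_g)d_gd_g^\sigma,\\
B_\xi&=\frac1e\sum_{g \in \Sigma_n}\xi(t_g)c_g, & B'_\xi&=\frac1e\sum_{g \in \Sigma_n}\xi(t_g)c_g^\sigma.
\end{align*}
They do not depend on $k$. We write $\Lambda_\xi(n)$, $A_\xi(n)$ and so on when $n$ needs to be specified. Put
$$P_\xi(X)=-B_\xi(X+k)+B'_\xi X-A_\xi X(X+k) \in W[X].$$
\end{defi}

\begin{prop}\label{expprop}
For $\xi,\eta \in \Xi_k$, there are $K_{\xi\eta},N_{\xi\eta} \in \DD$, depending only on $n$, $\xi$ and $\eta$, such that for all $\Phi \in V_k$,
$$n^{1-k}(T_n\Phi)_\xi=\big(\Lambda_\xi+\ell P_\xi(\theta)\big)\Phi_\xi+\ell\sum_{\eta}K_{\xi\eta}(k)\Phi_\eta+\varpi^3\sum_\eta N_{\xi\eta}(k)\Phi_\eta.$$
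Moreover, $K_{\xi\eta}=0$ unless $\xi\eta^{-1}=\alpha^{\pm 2}$. In particular, all $K_{\xi\eta}$ vanish if $\ell=5$.
\end{prop}
\begin{proof}
Identify $\varphi \in H$ with the function $x^{-k}\varphi(y/x)$. Then $y\partial_y$ acts as $\theta$ and $x\partial_x$ acts as $-k-\theta$. If $a+b=i+j$, then
$$x^ay^b\partial_x^i\partial_y^j=w^{b-j}(x^i\partial_x^i)(y^j\partial_y^j).$$
This is $w^{b-j}$ times a polynomial in $k$ and $\theta$ with integer coefficients, so it belongs to $\DD$.

Let $u=g(1+\ell c,d)$. It preserves the disc $|w-1|<1$. By Taylor's formula, substitution of $u$ acts on $H$ as
$$\sum_{i,j \geq 0}\frac{(\ell cx+\varpi d^\sigma y)^i(\varpi dx+\ell c^\sigma y)^j}{i!\,j!}\,\partial_x^i\partial_y^j.$$
Normalize the valuation so that $\ell$ has valuation $1$. The coefficients of the terms with $i+j=m$ have valuation at least $m/2$ if $m \leq 4$. For $m \geq 5$, they have valuation at least $m/2-(m-1)/4=(m+1)/4$. So these valuations tend to infinity and are at least $3/2$ for $m \geq 3$. Modulo $\varpi^3\DD$, the operator is therefore
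\begin{equation}\label{taylor}
\begin{split}
1&+\ell\big(c\,x\partial_x+c^\sigma y\partial_y+dd^\sigma xy\,\partial_x\partial_y\big)\\
&+\varpi\big(d^\sigma y\partial_x+d\,x\partial_y\big)+\frac{\ell}{2}\big((d^\sigma)^2y^2\partial_x^2+d^2x^2\partial_y^2\big).
\end{split}
\end{equation}

By linearity, we may assume that $\Phi(sv)=\eta(s)\Phi(v)$ for all $s \in \Delta$. For $g=t_gu \in \Sigma_n$, we then have $\Phi(gsv)=\eta(t_g)\eta(s)\Phi(s^{-1}usv)$. Replacing $u$ by $s^{-1}us$ fixes $c$, and multiplies $d$ and $d^\sigma$ by $\alpha(s)^{-1}$ and $\alpha(s)$, respectively. To obtain the $\xi$-component, we average over $s$ against $\xi(s)^{-1}$.

The first line of \eqref{taylor} survives this averaging only if $\xi=\eta$. After summing over $g$, it gives $\Lambda_\xi+\ell P_\xi(\theta)$. The terms with coefficient $\varpi$ survive only if $\xi\eta^{-1}=\alpha^{\pm 1}$. This never happens, as $\xi$ and $\eta$ are trivial on $\mu_e$ and $\alpha$ is not. The terms with coefficient $\ell/2$ survive only if $\xi\eta^{-1}=\alpha^{\pm 2}$, and they give $\ell K_{\xi\eta}$. For $\ell=5$, this case does not occur either, since $\alpha^2$ is non-trivial on $\mu_6$.
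\end{proof}

\subsection{The key estimate}
Fix $n$ and $k$. For $\lambda \in C$, put
$$Z(\lambda)=\{\xi \in \Xi_k \mid |\lambda-n^{k-1}\Lambda_\xi| \leq |\ell|\}.$$
Let $\delta_\xi$ be the degree of the reduction of $P_\xi$ modulo $\ell$.

\begin{prop}\label{keyprop}
Suppose that $\delta_\xi \geq 1$ for all $\xi \in Z(\lambda)$, and that no two elements of $Z(\lambda)$ have ratio $\alpha^{\pm 2}$. For $\Phi \in V_k$, let
$$\iota(\Phi)=\big((\theta^i\Phi_\xi)(1)\big)_{\xi \in Z(\lambda),\ 0 \leq i<\delta_\xi},$$
and let $|\iota(\Phi)|$ be the largest absolute value of its entries (or $0$ if there are none). Then
$$\|\Phi\| \leq \max\big(|\iota(\Phi)|,\ |\ell|^{-1}\|(T_n-\lambda)\Phi\|\big).$$
In particular, $\iota$ is injective on $\ker(T_n-\lambda \mid V_k)$, and this kernel has dimension at most $\sum_{\xi \in Z(\lambda)}\delta_\xi$.
\end{prop}
\begin{proof}
Let $M$ be the right side of the inequality, and put $\beta_\xi=(\Lambda_\xi-n^{1-k}\lambda)/\ell$. So $|\beta_\xi| \leq 1$ exactly when $\xi \in Z(\lambda)$. By Proposition~\ref{expprop},
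\begin{equation}\label{row}
\big(\beta_\xi+P_\xi(\theta)\big)\Phi_\xi=\frac{n^{1-k}}{\ell}\big((T_n-\lambda)\Phi\big)_\xi-\sum_\eta K_{\xi\eta}(k)\Phi_\eta-\varpi\sum_\eta N_{\xi\eta}(k)\Phi_\eta.
\end{equation}
Choose a real number $\rho<1$ such that $\rho \geq |\varpi|$, and $\rho \geq |\beta_\xi|^{-1}$ for all $\xi \notin Z(\lambda)$.

Suppose $\xi \notin Z(\lambda)$. The left side of \eqref{row} has norm $|\beta_\xi|\,\|\Phi_\xi\|$, and the right side has norm at most $\max(M,\|\Phi\|)$. Hence $\|\Phi_\xi\| \leq \max(M,\rho\|\Phi\|)$.

Suppose $\xi \in Z(\lambda)$. By hypothesis, only characters $\eta \notin Z(\lambda)$ contribute to the first sum in \eqref{row}. By the previous case, the right side has norm at most $\max(M,\rho\|\Phi\|)$. Lemma~\ref{odelem}, applied to $\beta_\xi+P_\xi$, gives $\|\Phi_\xi\| \leq \max(M,\rho\|\Phi\|)$ again.

Thus $\|\Phi\| \leq \max(M,\rho\|\Phi\|)$. As $\|\Phi\|$ is finite and $\rho<1$, we get $\|\Phi\| \leq M$.
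\end{proof}

\subsection{Computation of the coefficients}

\begin{lem}\label{rellem}
Let $\xi$ be a character of $\Delta$.
\begin{enumerate}
\item\label{rel1} Replacing $\xi$ by $\xi\nu$ multiplies each of $\Lambda_\xi$, $A_\xi$, $B_\xi$, $B'_\xi$ by $[n]$.
\item\label{rel2} $B_\xi+B'_\xi-A_\xi \equiv q_n\Lambda_\xi \pmod{\ell}$.
\item\label{rel3} $\Lambda_{\xi^\ell}=\Lambda_\xi$, $A_{\xi^\ell}=A_\xi$ and $B_{\xi^\ell}=B'_\xi$.
\item\label{rel4} Let $f \in M_k$ be defined over $\ZZ_\ell$, with $f(E_0,\omega_1) \neq 0$ and $T_nf=\lambda f$. If $\xi(t)=t^{-k}$ for all $t \in \Delta$, then
$$\lambda \equiv n^{k-1}(\Lambda_\xi-\ell kB_\xi) \pmod{\ell^2}.$$
\end{enumerate}
\end{lem}
\begin{proof}
For $g \in \Sigma_n$, we have
$$n=\det g=t_g^{\ell+1}\big((1+\ell c_g)(1+\ell c_g^\sigma)-\ell d_gd_g^\sigma\big).$$
So $\nu(t_g)=[n]$ and $c_g+c_g^\sigma-d_gd_g^\sigma \equiv q_n \pmod{\ell}$. This gives \eqref{rel1} and \eqref{rel2}. The involution $g(a,b) \mapsto g(a^\sigma,-b)$ of $\Sigma_n$ replaces $t_g$ by $t_g^\ell$ and $c_g$ by $c_g^\sigma$, and it preserves $d_gd_g^\sigma$. This gives \eqref{rel3}.

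For \eqref{rel4}, write $\varphi_f=\sum_i f_iw^i$. Then $f_0$ is a unit and $\varpi \mid f_i$ for $i \geq 1$. Invariance under $\mu_e$ says that $t^{-k}\alpha(t)^if_i=f_i$ for $t \in \mu_e$. Comparing $i=0$ with $i=1$, we find $f_1=0$. Hence $\varphi_f(\varpi z) \equiv f_0 \pmod{\varpi^3}$ for $z \in \OO_C$. Evaluating Proposition~\ref{linprop} at $v=(1,0)$ gives
$$\lambda f_0=\frac{n^{k-1}}{e}\sum_{g(a,b) \in \Sigma_n}a^{-k}\varphi_f(\varpi b/a) \equiv f_0\,\frac{n^{k-1}}{e}\sum_{g \in \Sigma_n}t_g^{-k}(1-\ell kc_g) \pmod{\varpi^3}.$$
After we cancel $f_0$, both sides lie in $W$. So the congruence holds modulo $\ell^2$.
\end{proof}

We denote the trivial character by $1$.

\begin{lem}\label{normlem}
We have $\Lambda_1=\sigma_1(n)$, $B'_1=B_1$, and
$$\ell B_1 \equiv \sigma_1(n)-\sigma_\ell(n), \qquad \ell A_1 \equiv (1+n^{\ell-1})\sigma_1(n)-2\sigma_\ell(n) \pmod{\ell^2}.$$
If $n=p$ is prime, then $B_1 \equiv pq_p$ and $A_1 \equiv (p-1)q_p \pmod{\ell}$.
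\end{lem}
\begin{proof}
The two equalities follow from Lemma~\ref{quatlem} and Lemma~\ref{rellem}\eqref{rel3}. The Eisenstein series of weight $\ell+1$ with constant term $1$ is $E_6$ for $\ell=5$ and $E_4^2$ for $\ell=7$. In view of the value of $j(E_0)$, it does not vanish at $E_0$. Parts \eqref{rel1} and \eqref{rel4} of Lemma~\ref{rellem}, with $\xi=\nu^{-1}$, give
$$\sigma_\ell(n) \equiv n^\ell[n]^{-1}\big(\sigma_1(n)-\ell(\ell+1)B_1\big) \pmod{\ell^2}.$$
By \eqref{fermat}, this is the congruence for $B_1$. The congruence for $A_1$ then follows from Lemma~\ref{rellem}\eqref{rel2} and \eqref{fermat}. For $n=p$, the right sides equal $p(1-p^{\ell-1})$ and $(p-1)(1-p^{\ell-1})$.
\end{proof}

\begin{lem}\label{kappalem}
Let $\ell=7$ and let $n=p$ be prime.
\begin{enumerate}
\item If $p$ satisfies (b), then $\Lambda_\kappa=A_\kappa=0$, and $B_\kappa=-B'_\kappa$ is a unit.
\item If $p$ satisfies (c), then $\Lambda_\kappa \equiv 2p^2 \pmod 7$, and $A_\kappa$ is a unit.
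\end{enumerate}
\end{lem}
\begin{proof}
We have $\kappa^7=\kappa\nu^3$ and $[p]^3=\chi(p)$. So parts \eqref{rel1} and \eqref{rel3} of Lemma~\ref{rellem} give
\begin{equation}\label{sym}
\Lambda_\kappa=\chi(p)\Lambda_\kappa, \qquad A_\kappa=\chi(p)A_\kappa, \qquad B'_\kappa=\chi(p)B_\kappa.
\end{equation}
The character $t \mapsto t^{-4}$ is $\kappa\nu^{-2}$. Applying Lemma~\ref{rellem}\eqref{rel4} to $E_4$, we obtain
\begin{equation}\label{efour}
\Lambda_\kappa-28B_\kappa \equiv [p]^2(1+p^{-3}) \pmod{49}.
\end{equation}
If $p$ satisfies (b), then $\chi(p)=-1$ and $7$ divides $1+p^3$ exactly once. So the first part follows from \eqref{sym} and \eqref{efour}.

Now suppose that $p$ satisfies (c). Then $[p]^3=1$, and the right side of \eqref{efour} is congruent to $[p]^2(2-21q_p)$. In particular, $\Lambda_\kappa \equiv 2p^2 \pmod 7$. By \eqref{sym} and Lemma~\ref{rellem}\eqref{rel2}, we have $2B_\kappa \equiv A_\kappa+2[p]^2q_p \pmod 7$. Substituting in \eqref{efour} gives $\Lambda_\kappa \equiv [p]^2(2+7q_p)+14A_\kappa \pmod{49}$. Squaring, we get
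\begin{equation}\label{square}
\Lambda_\kappa^2 \equiv 4p+56[p]^2A_\kappa \pmod{49}.
\end{equation}

It remains to identify $\Lambda_\kappa$. The ring $\OO$ is a maximal order of class number one in the quaternion algebra ramified at $7$ and $\infty$. View $\kappa$ as a character of $(\OO \otimes \ZZ_7)^\times$ through its quotient $\Delta$. It is trivial on $\OO^\times$ and on $\ZZ_7^\times$. So it extends to an automorphic form on this algebra which has trivial central character, is invariant at $\infty$, and is unramified outside $7$. This form has $T_p$-eigenvalue $\Lambda_\kappa=\Lambda_{\kappa^{-1}}$. As $\kappa \neq \kappa^7$, its local component at $7$ is two-dimensional of level zero.

By the Jacquet--Langlands correspondence (\cite{JL}), $\Lambda_\kappa$ is the $p$-th coefficient of a newform of weight $2$ on $\Gamma_0(49)$. There is only one such newform. It is attached to the elliptic curve $X_0(49)$, which has complex multiplication by $\ZZ[(1+\sqrt{-7})/2]$. The only units of this ring are $\pm 1$. So, in the notation of (c), $\Lambda_\kappa=\pm r$ and $\Lambda_\kappa^2-4p=-7s^2$. Since $7 \nmid s$, \eqref{square} shows that $A_\kappa$ is a unit.
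\end{proof}

\section{Simplicity of Hecke eigenvalues}\label{mainsec}

\subsection{Main theorem and its proof}
We treat the two values of $\ell$ in turn.

\begin{thm}\label{fivethm}
Let $n$ be prime to $5$ and suppose that
$$(1+n^4)\sigma_1(n) \not\equiv 2\sigma_5(n) \pmod{25}.$$
If $n \equiv \pm 2 \pmod 5$, suppose also that $5 \nmid \sigma_1(n)$. Then $T_n$ has no repeated eigenvalue on $M_k$, for any $k$. The hypotheses hold if $n$ is a prime satisfying (a).
\end{thm}
\begin{proof}
Take $\ell=5$. By Lemma~\ref{normlem}, $A_1$ is a unit. By \eqref{chars} and Lemma~\ref{rellem}\eqref{rel1}, we get $\delta_\xi=2$ for both $\xi \in \Xi_k$. The ratio of these two characters is not $\alpha^{\pm 2}$. So Proposition~\ref{keyprop} applies to every $\lambda$.

Let $\lambda$ be an eigenvalue of multiplicity $m$ on $M_k$. If $\chi(n)=1$, then Propositions~\ref{doubleprop} and~\ref{keyprop} give $4m \leq 4$. If $\chi(n)=-1$, then the two numbers $\Lambda_\xi$ are $\pm[n]^j\sigma_1(n)$, which are distinct modulo $5$. So $Z(\lambda)$ has at most one element, and the same propositions give $2m \leq 2$.

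A prime $p$ satisfies (a) exactly when $(p-1)q_p$ is a unit. Moreover, $5 \nmid 1+p$ if $p \equiv \pm 2 \pmod 5$. So the last assertion follows from Lemma~\ref{normlem}.
\end{proof}

\begin{thm}\label{seventhm}
If the prime $p$ satisfies (b) or (c), then $T_p$ has no repeated eigenvalue on $M_k$, for any $k$.
\end{thm}
\begin{proof}
Take $\ell=7$. In both cases, $(p-1)q_p$ is a unit. Lemmas~\ref{rellem}, \ref{normlem} and~\ref{kappalem} give the following values of $[p]^{-j}\Lambda_\xi$ modulo $7$ and of $\delta_\xi$:
$$
\begin{array}{c|cc|cc}
 & \multicolumn{2}{c|}{\text{(b)}} & \multicolumn{2}{c}{\text{(c)}}\\
\xi & [p]^{-j}\Lambda_\xi & \delta_\xi & [p]^{-j}\Lambda_\xi & \delta_\xi\\ \hline
\nu^j & 1+p & 2 & 1+p & 2\\
\nu^j\kappa & 0 & 1 & 2p^2 & 2\\
\nu^j\kappa^2 & -(1+p) & 2 & 1+p & 2\\
\nu^j\kappa^3 & 0 & 1 & 2p^2 & 2
\end{array}
$$
Let $\lambda$ be an eigenvalue of multiplicity $m$ on $M_k$. Recall that $\alpha^{\pm 2}=\kappa^{\pm 1}$.

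\textbf{Case (b):} Here $p \equiv 3$ or $5 \pmod 7$, so $1+p$, $-(1+p)$ and $0$ are distinct modulo $7$. Hence $Z(\lambda)$ is contained in one of the sets $\{\nu^j\}$, $\{\nu^j\kappa^2\}$ and $\{\nu^j\kappa,\nu^j\kappa^3\}$. Proposition~\ref{keyprop} applies and bounds the dimension of the eigenspace in $V_k$ by $2$. Proposition~\ref{doubleprop} gives $2m \leq 2$.

\textbf{Case (c):} Here $p \equiv 2$ or $4 \pmod 7$, so $1+p \not\equiv 2p^2 \pmod 7$. Hence $Z(\lambda)$ is contained in $\{\nu^j,\nu^j\kappa^2\}$ or in $\{\nu^j\kappa,\nu^j\kappa^3\}$. Proposition~\ref{keyprop} applies and bounds the dimension by $4$. As $\chi(p)=1$, Proposition~\ref{doubleprop} gives $4m \leq 4$.
\end{proof}

This completes the proof of Theorem~\ref{thma}.

\begin{lem}\label{denslem}
The set $\PP$ has natural density $199/245$.
\end{lem}
\begin{proof}
Conditions (a) and (b) hold with densities $12/20$ and $12/42$, respectively. The primes of order $21$ modulo $49$ have density $12/42$. They split in $\mathfrak{o}=\ZZ[(1+\sqrt{-7})/2]$, which is a principal ideal domain. So each of them is the norm of an element $z=(r+s\sqrt{-7})/2$ of $\mathfrak{o}$, unique up to sign and conjugation. We have $7 \mid s$ exactly when $z$ has trivial image in the group $Q=(\mathfrak{o}/7\mathfrak{o})^\times/(\ZZ/7\ZZ)^\times$, which has order $7$.

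The norm and the projection to $Q$ define a homomorphism
$$(\mathfrak{o}/1225\mathfrak{o})^\times/\{\pm 1\} \to (\ZZ/25\ZZ)^\times \times \big((\ZZ/49\ZZ)^\times\big)^2 \times Q,$$
where the middle factor is the subgroup of squares. It is surjective: $5$ is unramified in $\mathfrak{o}$, and rational integers produce all squares modulo $49$ while having trivial image in $Q$. Prime ideals are equidistributed in ray class groups. So (c) has density $\frac{12}{42}\cdot\frac67=\frac{12}{49}$, and it is independent of (a). Condition (b) is also independent of (a), and it is incompatible with (c). Therefore, the complement of $\PP$ has density
$$\frac25\Big(1-\frac{14}{49}-\frac{12}{49}\Big)=\frac{46}{245}.$$
\end{proof}

\subsection{A consequence for Hecke algebras}

\begin{cor}\label{fieldcor}
Let $p \in \PP$. For every $k$, the $\QQ$-algebra generated by the Hecke operators on $S_k$ is $\QQ[T_p]$, and the coefficient field of every eigenform $f$ is $\QQ(a_p(f))$. If some Hecke operator has irreducible characteristic polynomial on $S_k$, then so does $T_p$.
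\end{cor}
\begin{proof}
The Hecke algebra has dimension $\dim S_k$ over $\QQ$. By Theorem~\ref{thma}, so does its subalgebra $\QQ[T_p]$. This gives the first assertion, and also the second, since Eisenstein series have rational coefficients. Under the last hypothesis, the Hecke algebra is a field of degree $\dim S_k$, and $T_p$ generates it.
\end{proof}

\section{Application to comparison of eigenforms}\label{appsec}

\subsection{Preliminary results}
Let $p$ be a prime which is a primitive root modulo $\ell^2$, and let $f \in M_k$ be an eigenform. Put $Z_f=Z(a_p(f))$, where we take $n=p$ in the definition of $Z(\lambda)$.

By Lemmas~\ref{rellem}, \ref{normlem} and~\ref{kappalem}, the numbers $\Lambda_\xi(p)$ for $\xi \in \Xi_k$ are the two units $\pm[p]^j(1+p)$ and, if $\ell=7$, the number $0$ taken twice. In particular, any two of them are either equal or distinct modulo $\ell$. As in \S\ref{mainsec}, Proposition~\ref{keyprop} applies, and $\sum_{\xi \in Z_f}\delta_\xi \leq 2$. By Proposition~\ref{doubleprop}, equality holds. So $Z_f$ is non-empty, and $\iota$ takes values in $C^2$. We fix $\xi \in Z_f$ and order the two entries of $\iota$ so that the first is $\Phi \mapsto \Phi_\xi(1)$.

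\begin{lem}\label{normalizelem}
There is a $\Phi \in V_k$ such that $\iota(\Phi)=(1,0)$, $\|\Phi\|=1$, and $T_n\Phi=a_n(f)\Phi$ for all $n$ prime to $\ell$.
\end{lem}
\begin{proof}
Proposition~\ref{doubleprop} gives a two-dimensional subspace of $V_k$ on which every $T_n$ acts by $a_n(f)$. By Proposition~\ref{keyprop}, $\iota$ maps it isomorphically onto $C^2$, and $\|\Phi\| \leq |\iota(\Phi)|$ on it. The reverse inequality holds by definition of the norm.
\end{proof}

\subsection{Congruences in a fixed weight}\label{congsec}

\begin{proof}[Proof of Theorem~\ref{thmb}]
Embed the coefficients of $f$ and $f'$ in $C$ by means of $\mathfrak{l}$, and put $\epsilon=|a_p(f)-a_p(f')|$. We must show that $|a_n(f)-a_n(f')| \leq \epsilon$. As Hecke eigenvalues are integral, we may assume $\epsilon<1$. The description of the numbers $\Lambda_\xi(p)$ above then shows that $Z_f=Z_{f'}$. So we can use the same $\xi$ and $\iota$ for both forms.

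Let $\Phi$ and $\Phi'$ be the functions attached to $f$ and $f'$ by Lemma~\ref{normalizelem}, and put $\Psi=\Phi-\Phi'$. Then $\iota(\Psi)=0$ and
$$(T_p-a_p(f))\Psi=(a_p(f)-a_p(f'))\Phi'.$$
Proposition~\ref{keyprop} gives $\|\Psi\| \leq \epsilon/|\ell|$. On the other hand, $a_n(f)-a_n(f')=(T_n\Psi)_\xi(1)$. Since $\Psi_\xi(1)=0$, the constant $\Lambda_\xi(n)$ in Proposition~\ref{expprop} contributes nothing to this value. All the other terms are divisible by $\ell$. Hence $|a_n(f)-a_n(f')| \leq |\ell|\,\|\Psi\| \leq \epsilon$.
\end{proof}

\subsection{Varying the weight}
Theorem~\ref{thmc} is the case $(p_1,p_2)=(2,3)$ of the following result.

\begin{thm}\label{twothm}
Let $p_1$ be a prime which is a primitive root modulo $25$. Let $p_2$ be a prime satisfying (a), with $p_2 \not\equiv p_1 \pmod 5$. If $f \in M_k$ and $f' \in M_{k'}$ are eigenforms such that $a_{p_i}(f)=a_{p_i}(f')$ for $i=1,2$, then $k=k'$ and $f=f'$.
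\end{thm}
\begin{proof}
Take $\ell=5$ and $p=p_1$, and put $\lambda_i=a_{p_i}(f)$. We have $Z_f=\{\nu^j\}$ for some $j$ with $2j \equiv -k \pmod 4$, and
$$\lambda_1 \equiv p_1^{k-1+j}(1+p_1) \equiv p_1^{-1-j}(1+p_1) \pmod 5.$$
As $p_1$ has order $4$ modulo $5$, the number $\lambda_1$ determines $j$ modulo $4$. Therefore $k \equiv k' \pmod 4$, and $Z_f=Z_{f'}=\{\xi\}$ with $\xi=\nu^j$. If $k=k'$, then $f=f'$ by Theorem~\ref{thma}. So assume that $h=k-k'$ is non-zero.

We identify $V_k$ with $V_{k'}$ by \eqref{decomp}. Let $T_{p_i}$ and $T'_{p_i}$ be the operators in weights $k$ and $k'$, respectively. In both weights, $\iota(\Phi)=(\Phi_\xi(1),(\theta\Phi_\xi)(1))$. Let $\Phi$ and $\Phi'$ be attached to $f$ and $f'$ by Lemma~\ref{normalizelem}, and put $\Psi=\Phi-\Phi'$. Then $\iota(\Psi)=0$ and
\begin{equation}\label{diffeq}
(T_{p_i}-\lambda_i)\Psi=-(T_{p_i}-T'_{p_i})\Phi'.
\end{equation}
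Below, $O(c)$ stands for an element of $H$ of norm at most $|c|$.

We first compute the right side of \eqref{diffeq}. Since $4 \mid h$, we have $p_i^h \equiv 1+5hq_{p_i} \pmod{25h\ZZ_5}$. The polynomials $P_\xi$ in weights $k$ and $k'$ differ by $-h(B_\xi+A_\xi X)$. So Proposition~\ref{expprop} and \eqref{lip} show that $T_{p_i}-T'_{p_i}$ has norm at most $|5h|$, and that
$$\big((T_{p_i}-T'_{p_i})\Phi'\big)_\xi=5h\,p_i^{k-1}\big(q_{p_i}\Lambda_\xi(p_i)-B_\xi(p_i)-A_\xi(p_i)\theta\big)\Phi'_\xi+O(\varpi^3h).$$
By Lemma~\ref{rellem}\eqref{rel1} and Lemma~\ref{normlem}, the number $u_i=p_i^{k-1}A_\xi(p_i)$ is a unit, and
$$q_{p_i}\Lambda_\xi(p_i)-B_\xi(p_i) \equiv [p_i]^jq_{p_i} \equiv \frac{A_\xi(p_i)}{p_i-1} \pmod 5.$$
Hence
\begin{equation}\label{right}
\big((T_{p_i}-T'_{p_i})\Phi'\big)_\xi=5hu_i\Big(\frac{1}{p_i-1}-\theta\Big)\Phi'_\xi+O(\varpi^3h).
\end{equation}
Moreover, \eqref{diffeq} for $i=1$ and Proposition~\ref{keyprop} give $\|\Psi\| \leq |h|$.

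We turn to the left side of \eqref{diffeq}. As $B_\xi=B'_\xi$, the polynomial $P_\xi$ is $-A_\xi X(X+k)$ plus a constant. By Proposition~\ref{expprop}, there are constants $b_i \in C$ such that
\begin{equation}\label{left}
\big((T_{p_i}-\lambda_i)\Theta\big)_\xi=5u_i\big(b_i-\theta(\theta+k)\big)\Theta_\xi+O(\varpi^3)
\end{equation}
for all $\Theta \in V_k$ with $\|\Theta\| \leq 1$. Taking $\Theta=\Phi$ and evaluating at $w=1$, we see that both $b_1$ and $b_2$ are congruent to $(\theta(\theta+k)\Phi_\xi)(1)$ modulo $\varpi$.

Finally, take $\Theta=\Psi/h$. Combining \eqref{diffeq}, \eqref{right} and \eqref{left}, we obtain
$$\big(b_i-\theta(\theta+k)\big)\Theta_\xi=\Big(\theta-\frac{1}{p_i-1}\Big)\Phi'_\xi+O(\varpi) \qquad (i=1,2).$$
Subtract these two equations and evaluate at $w=1$. As $b_1 \equiv b_2 \pmod{\varpi}$ and $\Phi'_\xi(1)=1$, we get
$$\frac{1}{p_1-1} \equiv \frac{1}{p_2-1} \pmod{\varpi}.$$
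This contradicts $p_1 \not\equiv p_2 \pmod 5$.
\end{proof}

\end{document}
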